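\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Res}{Res}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hh}{\widehat h}
\begin{document}

\title[Simultaneously preperiodic points for rational maps]{Simultaneously preperiodic points for families of rational maps in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a variety over an algebraically closed field of characteristic $p>0$. Consider $n>\dim S$ families of separable rational maps on $S$, each with a marked point, none of them a polynomial whose degree is a power of $p$. Suppose that there is a Zariski dense set of parameters at which all the marked points are preperiodic and none of the maps is postcritically finite. We prove that one of the marked points is identically preperiodic or two of them are dynamically related. The degrees may differ, and wild ramification is allowed. For such one-parameter families over $\overline{\mathbb F}_p$ which are not identically postcritically finite, we deduce a necessary and sufficient condition for two arbitrary moving points to be simultaneously preperiodic infinitely often.
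\end{abstract}
\maketitle

\section{Introduction}\label{Sec1}

Throughout, $L$ is an algebraically closed field of characteristic $p>0$, and $k=\overline{\F}_p\subset L$. Varieties and subvarieties are irreducible. Let $S$ be a variety over $L$ with function field $F$. A \emph{marked pair} $(f,a)$ on $S$ consists of a rational map $f\in F(X)$ of degree $d_f\ge2$ and a point $a\in\PP^1(F)$. We write $a_m:=f^m(a)$. For $t$ in a dense open subset of $S$, we obtain specializations $f_t$ and $a_m(t)$.

A separable map is \emph{postcritically finite} (PCF) if all of its critical points are preperiodic. We call $f$ a \emph{polynomial} if it is conjugate to one over $\overline F$. We call $f$, or the pair $(f,a)$, \emph{admissible} if $f$ is separable and is not a polynomial whose degree is a power of $p$. Two pairs $(f,a)$ and $(g,b)$ are \emph{related} if there is an irreducible curve $Y\subset\PP^1\times\PP^1$ over $\overline F$, dominating both factors, such that
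\begin{equation*}
(f^r,g^s)(Y)=Y\quad\text{and}\quad(a_m,b_{m'})\in Y\qquad\text{for some }r,s\ge1\text{ and }m,m'\ge0.
\end{equation*}

Baker and DeMarco \cite{BD11} proved that $\alpha,\beta\in\mathbb C$ are both preperiodic under $X^d+\lambda$ for infinitely many $\lambda$ exactly when $\alpha^d=\beta^d$. This was extended to more general one-parameter families of polynomials in \cite{GHT13,BD13,FG22}. Very recently, Ji and Xie \cite{JX26} treated non-exceptional complex rational maps over a base of any dimension.

The published results in characteristic $p$ concern particular one-parameter families of polynomials. Ghioca and Hsia \cite{GH13} studied certain families of Drinfeld modules, and Ghioca \cite{Ghi26} settled the case of $X^d+\lambda$. After further work in \cite{GH26,LN25}, Lee and Nam \cite[Theorem 1.1]{LN26} settled the case of $h(X)+\lambda$, where $h\in k[X]$ and $h-h(0)$ is non-additive. Two points $\alpha,\beta\in L$ are then simultaneously preperiodic for infinitely many $\lambda$ exactly when both lie in $k$ or $h(\beta)-h(\alpha)$ lies in an explicit finite group. In this paper, we allow rational maps, arbitrary coefficients, moving points, and any number of parameters.

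\begin{theorem}\label{thm11}
Let $(f_1,\alpha_1),\ldots,(f_n,\alpha_n)$ be admissible pairs on $S$, where $n>\dim S$. Assume that
\begin{equation*}
\{t\in S(L):\text{for every }i,\ \alpha_i(t)\text{ is preperiodic under }f_{i,t}\text{ and }f_{i,t}\text{ is not PCF}\}
\end{equation*}
is Zariski dense in $S$. Then some $\alpha_i$ is preperiodic under $f_i$, or two of the pairs are related.
\end{theorem}

Every separable map over $k$ is PCF, so the condition on $f_{i,t}$ accounts for the alternative $\alpha,\beta\in k$ above. For one-parameter families defined over $k$, we obtain the following criterion.

\begin{corollary}\label{cor12}
Let $f,g\in k(\lambda)(X)$ be admissible and not PCF, and let $a,b\in\PP^1(L(\lambda))$. The following conditions are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $a(\lambda)$ and $b(\lambda)$ are preperiodic under $f_\lambda$ and $g_\lambda$, respectively, for infinitely many $\lambda\in L$;
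\item $a,b\in\PP^1(k(\lambda))$, or one of $a,b$ is preperiodic, or $(f,a)$ and $(g,b)$ are related.
\end{enumerate}
\end{corollary}

In Theorem \ref{thm11}, it would not suffice to exclude the maps that can be defined over $k$.

\begin{example}\label{exmp13}
Let $p$ be odd, let $E/L$ be an elliptic curve with $j(E)\notin k$, and let $f$ be the Latt\`es map induced by multiplication by $2$. It is admissible and PCF. On $S=E\times E$, the marked points $x(P)$, $x(Q)$ and $x(P+Q)$ are preperiodic at every torsion point $(P,Q)$. Any two of them are algebraically independent over $L$, so none is preperiodic and no two are related.
\end{example}

The main case is that of two pairs on a curve, where equidistribution shows that the two bifurcation measures are proportional. Over $\mathbb C$, one continues with a rigidity theorem for Julia sets. Such theorems hold in residue characteristic zero \cite{GY26,JY26}, but they fail in positive residue characteristic; see the introduction of \cite{GY26}. We use a global argument instead. Consider the parameters $t$ at which $a_n(t)$ equals a chosen preperiodic point of the Fatou set. For a positive proportion of them, a suitable iterate of $b(t)$ avoids a set carrying almost all of the equilibrium measure of $g_t$. Equidistribution on $S\times\PP^1$ then forces many of these points onto a fixed curve, and an auxiliary polynomial produces the relation. Polynomials need not have a suitable point in the Fatou set, and they are treated separately.

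Section \ref{Sec2} contains the global tools and Section \ref{Sec3} the local estimates. We treat two marked points in Section \ref{Sec4} and complete the proofs in Section \ref{Sec5}. Several ideas come from the complex setting. Passing between parameter space and phase space along expanding orbits is the strategy of \cite{JX23,JX26}, and parameter exclusion goes back to Jakobson \cite{Jak81}. Lemma \ref{lem23} and its use in an induction have a complex counterpart in \cite[Lemma 9.1]{JX26}, proved by other means. The last step of Subsection \ref{Sub43} adapts the use of polynomial parts of B\"ottcher coordinates in \cite{BD13}.

\section{Heights and preperiodic subvarieties}\label{Sec2}

The letters $C$ and $c$ denote large and small positive constants, which may change from line to line.

\subsection{Canonical heights and equidistribution}\label{Sub21}

Let $Z$ be a quasi-projective variety of dimension $N\ge1$ over an algebraically closed field $k_0\supseteq k$. Let $A$ be a very ample class on a projective closure of $Z$. Given a pair $(f,a)$ of degree $d$, we shrink $Z$ so that $a$ is a morphism and $f$ has a homogeneous lift with invertible resultant.

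By \cite[Theorem 6.1.1]{YZ}, the classes $d^{-m}(f^m)^*\OO(1)$ converge to a nef adelic line bundle $D_f$ on $Z\times\PP^1$. Set $D_a:=a^*D_f$. Its formation commutes with restriction to subvarieties. If $a_m^*\OO(1)$ is computed on the closure of the graph of $a_m$, then $d^mD_a-a_m^*\OO(1)$ is bounded above and below by boundary divisors independent of $m$. For nef classes $D_1,\ldots,D_n$ with $n\le N$, write
\begin{equation*}
[D_1\cdots D_n]_Z:=D_1\cdots D_n\cdot A^{N-n}\ge0.
\end{equation*}
Then $\hh(a):=[D_a]_Z$ is the canonical height of $a$ over $k_0(Z)$. If $k_0=k$, the Northcott property shows that $\hh(a)=0$ exactly when $a$ is preperiodic. If $Z$ is a curve and $k_0$ is arbitrary, then $\hh(a)=0$ implies that $a$ is preperiodic or that $(f,a)$ is conjugate to a pair defined over $k_0$ \cite{Bak09}.

\begin{theorem}\label{thm21}
(Yuan--Zhang \cite{YZ}) Let $K$ be the function field of a curve over $k_0$, and let $X$ be a quasi-projective variety over $K$. Let $D$ be a nef adelic line bundle on $X$ whose geometric degree $\deg D$ is positive. Let $(x_j)$ be a generic sequence in $X(\overline K)$ with $h_D(x_j)=0$.
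\begin{enumerate}[label=(\alph*)]
\item At every place $v$ of $K$, the Galois orbits of the $x_j$ equidistribute on the Berkovich space $X_v^{\mathrm{an}}$ towards the normalized Chambert-Loir measure of $D$.
\item If $X$ is a curve, then $h_M(x_j)\to D\cdot M/\deg D$ for every integrable adelic line bundle $M$.
\end{enumerate}
\end{theorem}

Indeed, the fundamental inequality gives $D^{\dim X+1}=0$, so (a) is \cite[Theorem 5.4.3]{YZ}. Part (b) is the variational principle behind it. If $D\cdot M>0$, then $D+\varepsilon M$ is big for small $\varepsilon>0$ by Siu's inequality \cite[Theorem 5.2.2]{YZ}, and hence $h_M(x_j)\ge0$ for large $j$. Apply this to $\pm M$ plus a multiple of a fiber.

\subsection{Intersection numbers and preperiodic hypersurfaces}\label{Sub22}

\begin{lemma}\label{lem22}
Let $(f_i,\alpha_i)$, $1\le i\le n\le N$, be pairs on $Z$. Assume that the subvarieties of codimension less than $n$ on which every $\alpha_i$ is preperiodic have Zariski dense union. Then $[D_{\alpha_1}\cdots D_{\alpha_n}]_Z=0$.
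\end{lemma}

\begin{proof}
After enlarging $k_0$ and cutting by $N-n$ generic hyperplanes, we may assume that $N=n$. Then $D=\sum_iD_{\alpha_i}$ has degree zero on a Zariski dense family of curves. If the product were positive, then $D^n>0$. By Siu's inequality, a multiple of $D-\varepsilon A$ would be effective for some $\varepsilon>0$. Thus $D$ would have positive degree on every curve outside a proper closed subset.
\end{proof}

\begin{lemma}\label{lem23}
Assume that $N\ge2$ and $\hh(a)>0$. Let $H\subset Z$ be a hypersurface on which $a$ is preperiodic. Let $\Theta$ be a product of $N-1$ classes, each equal to $A$ or to the class of a marked pair. If $D_a\cdot\Theta=0$, then $\Theta|_H=0$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is normal and that the orbit of $a|_H$ avoids $\infty$. Choose a uniformizer $u_1$ along $H$, and functions $u_2,\ldots,u_N$ restricting to a separating transcendence basis of $k_0(H)$. They identify the completed local ring along $H$ with $k_0(H)[[u_1]]$.

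Expand $a$ in $u_1$, and expand $f(x+z)$ in $(u_1,z)$ for each of the finitely many points $x$ in the orbit of $a|_H$. By Eisenstein's theorem on algebraic power series, there is a divisor $E\ge0$ on a normal projective model of $H$ such that the coefficients in total degree $i\ge1$ have poles bounded by $iE$. By induction on $m$, the coefficient of $u_1^i$ in $a_m$ has poles bounded by $(m+1)iE$ for $i\ge1$.

Fix $M\ge1$, take $m$ large, and put $\ell=m^{N+1}$. Consider the polynomials $P\in k_0[u_1,\ldots,u_N,X]$ of degree at most $\ell$ in $u$ and at most $\ell$ in $X$. They form a space of dimension at least $\ell^{N+1}/N!$. By the bound on poles, the vanishing of $P(u,a_m)$ to order $M\ell$ along $H$ amounts to at most $C(Mm\ell)^N$ linear conditions. Thus some $P\ne0$ satisfies them. Moreover, $P(u,a_m)\ne0$, because the roots of $P(u,X)$ have height $O(\ell)$, while $a_m$ has height $d^m\hh(a)+O(1)$.

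The function $P(u,a_m)$ is a section of $\ell(E'+a_m^*\OO(1))$, where $E'$ is a fixed Cartier divisor bounding the poles of the $u_i$. Intersecting its divisor with $\Theta$ gives
\begin{equation*}
M\,\Theta|_H\le(E'+a_m^*\OO(1))\cdot\Theta\le d^mD_a\cdot\Theta+C=C.
\end{equation*}
Since $C$ is independent of $m$ and $M$, the lemma follows.
\end{proof}

Combining the two lemmas with the Northcott property gives the following dichotomy.

\begin{corollary}\label{cor24}
Let $k_0=k$ and $N\ge2$. Let $(f,a)$ and $(g,b)$ be pairs on $Z$, with $a$ not preperiodic. Among the hypersurfaces on which $a$ is preperiodic, $b$ is preperiodic either on all or on only finitely many.
\end{corollary}

The next proof uses the pigeonhole argument of \cite[Theorem 4.3]{LN26}.

\begin{lemma}\label{lem25}
Assume that $\hh(a)>0$ and that $x\in\PP^1(k_0(Z))$ has infinite backward orbit. Then there are infinitely many hypersurfaces on which $a_m=x$ for some $m$.
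\end{lemma}

\begin{proof}
Passing to a finite cover and an iterated preimage of $x$, we may assume that $x$ is not periodic. Up to a bounded error, the height of $a_m$ is a weighted sum of the numbers $-\log\dist_w(a_m,x)$ over the places $w$ of $k_0(Z)$. Suppose that only a finite set $T$ of places ever contributes. Then each large $m$ has a place $w\in T$ with $\dist_w(a_m,x)\le\exp(-cd^m)$. Hence, for some $w\in T$ and $1\le l\le|T|$, both $a_m$ and $a_{m+l}$ tend to $x$ at $w$ along a subsequence. This gives $f^l(x)=x$, a contradiction.
\end{proof}

\subsection{Dynamical relations}\label{Sub23}

In the next two lemmas, $(f,a)$ and $(g,b)$ are separable pairs of positive canonical height on a curve with function field $F$. We put $d=d_f$, and $n\mapsto n'$ denotes a nondecreasing map with $d_g^{n'}\asymp d^n$.

\begin{lemma}\label{lem26}
If the points $(a_n,b_{n'})$ are not Zariski dense in $(\PP^1\times\PP^1)_{\overline F}$, then the pairs are related.
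\end{lemma}

\begin{proof}
Consider the curves which are components of their Zariski closure. They dominate both factors, since the heights of $a_n$ and $b_{n'}$ tend to infinity. The increments $(n+1)'-n'$ are bounded, so each of these curves is mapped onto one of them by $(f,g^l)$ for some $l\ge0$. Hence one of them is invariant under some $(f^r,g^s)$ with $r\ge1$. Comparing degrees gives $d^r=d_g^s$, so $s\ge1$.
\end{proof}

The following lemma is a greatest common divisor estimate along an orbit; see \cite{Mat25} for related estimates.

\begin{lemma}\label{lem27}
Let $x\in\PP^1(F)$ be non-periodic, and let $Y_0\subset\PP^1(\overline F)$ be finite. Assume that for every large $n$, at least $cd^n$ parameters $t$ satisfy $a_n(t)=x(t)$ and $b_{n'}(t)\in Y_0(t)$. Then the pairs are related.
\end{lemma}

\begin{proof}
After a finite extension, $Y_0$ and the critical points of $f$ and $g$ are $F$-rational. All iterated preimages of $F$-rational points are then separable over $F$, since a preimage which is not critical is a simple root. Let $X_i=f^{-i}(x)$, and let $Y_i$ be the union of the sets $g^{-l}(Y_0)$ over all values of $l=(n+i)'-n'$. The sets $X_i$ are pairwise disjoint, and $|X_i\times Y_i|\le Cd^{2i}$.

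Fix $I\ge1$. Let $F'/F$ be a finite separable extension containing $X_i$ and $Y_i$ for $1\le i\le I$, and choose coordinates in which these points are finite. Counting conditions gives a nonzero $P\in F'[X,Y]$ of degree at most $C\sqrt I\,d^I$ which vanishes to order $d^{I-i}$ on $X_i\times Y_i$ for $1\le i\le I$.

Suppose that $P(a_n,b_{n'})\ne0$. This function has at most $[F':F]\,C\sqrt I\,d^{I+n}+O(1)$ poles. On the other hand, apply the hypothesis at the times $n+i$. Discard the finitely many points where $F'/F$ is ramified, where two points of $\bigcup_iX_i$ meet, or where a coefficient of $P$ or a point of some $X_i\cup Y_i$ has a pole. Counting multiplicities, we find at least
\begin{equation*}
[F':F]\sum_{i=1}^Id^{I-i}\cdot cd^{n+i}-O(1)=[F':F]\,cId^{I+n}-O(1)
\end{equation*}
zeros. Here $c$ and $C$ are independent of $I$, and the terms $O(1)$ are independent of $n$. If $c\sqrt I>C$, it follows that $P(a_n,b_{n'})=0$ for all large $n$. Now apply Lemma \ref{lem26}.
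\end{proof}

\begin{lemma}\label{lem28}
Let $(f,a)$ and $(g,b)$ be related pairs on $Z$, with neither point preperiodic. Suppose that both points are preperiodic on a hypersurface $H$, and that their cycles on $H$ have nonzero multipliers. Then these multipliers are multiplicatively dependent.
\end{lemma}

\begin{proof}
Suppose not. Pass to a finite cover and complete along $H$, so as to work over $k_1[[t]]$ with $k_1=\overline{k_0(H)}$. After iterating, we may assume that $(a,b)$ lies on an $(f,g)$-invariant curve and is congruent modulo $t$ to a fixed point. The multipliers are not roots of unity modulo $t$. Hence there are formal coordinates in which $(f,g)$ becomes $(z,w)\mapsto(\lambda z,\lambda'w)$. The coordinates $z_0,w_0\in tk_1[[t]]$ of $(a,b)$ are nonzero. An equation $\sum R_{ij}z^iw^j$ of the curve, with $R_{ij}\in k_1[[t]]$, gives
\begin{equation*}
\sum_{i,j}R_{ij}z_0^iw_0^j\,(\lambda^i\lambda'^j)^m=0\quad(m\ge0).
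\end{equation*}
The finitely many terms of least valuation give a nontrivial linear relation between geometric sequences in $k_1$ with distinct nonzero ratios. This is impossible.
\end{proof}

\section{Local estimates}\label{Sec3}

In this section we work over a complete algebraically closed nonarchimedean field whose value group contains $e=\exp(1)$. Disks are subsets of the Berkovich line, and are closed unless stated otherwise. Distances and diameters in the phase space $\PP^1$ are spherical, and $\zeta_0$ is the Gauss point. We normalize the Laplacian by $\Delta\log|z|=\delta_0-\delta_\infty$, and write $\|\Delta u\|$ for its total variation. We refer to \cite{BR10,Ben19,FRL10} for the basic theory. In particular, the equilibrium measure $\mu_f$ is ergodic, it is the limit distribution of the preimages of any point with infinite backward orbit when $f$ is separable, and it has no atoms unless $f$ has potential good reduction.

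\subsection{Potentials and Lyapunov exponents}\label{Sub31}

Let $(f,a)$ be a separable pair of degree $d$ on a curve. Let $t$ be a local coordinate at a point $t=0$ where $f_0$ is separable of degree $d$. Write $f^\#$ for the spherical derivative and $\mu_t$ for $\mu_{f_t}$. The following facts hold uniformly for $t$ near $0$.
\begin{enumerate}[label=(P\arabic*)]
\item The maps $f_t(x)$ and $f_t^\#(x)$ are $C$-Lipschitz in $(t,x)$, in the ultrametric sense, and $f_t^\#\le C$. There is $\kappa>0$ such that $f_t$ maps $B(x,r)$ bijectively onto $B(f_t(x),rf_t^\#(x))$ whenever $r\le\kappa f_t^\#(x)$.
\item We have $\mu_t=\delta_{\zeta_0}+\Delta G_t$, where $G_t(x)$ is bounded and $\sigma$-H\"older in $(t,x)$ for some $\sigma>0$.
\item If $\Delta u$ is a finite combination of Dirac masses and $\bar u=\int u\,d\mu_t$, then
\begin{equation*}
\|u-\bar u\|_{L^2(\mu_t)}\le C\|\Delta u\|\quad\text{and}\quad|u(y)-\bar u|\le C\|\Delta u\|(1-\log\diam y).
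\end{equation*}
\end{enumerate}
Here (P1) follows from Taylor expansion. For (P2), we have $G_t=\sum_{i\ge0}d^{-i}H_t\circ f_t^i$ with $H$ bounded and Lipschitz. It follows that $\mu_t(B(x,r))\le Cr^\sigma$, and (P3) is obtained by writing $u$ as a constant plus the logarithmic potential of $\Delta u$.

The \emph{bifurcation measure} is $\mu_a:=\lim d^{-n}a_n^*\delta_{\zeta_0}$. For every $n\ge0$ and every classical $s$ near $0$, we have
\begin{equation}\label{eq3a}
d^n\mu_a=a_n^*\delta_{\zeta_0}+\Delta_t\,G_t(a_n(t))=a_n^*\mu_s+\Delta_t\,(G_t-G_s)(a_n(t)).
\end{equation}

The \emph{Lyapunov exponent} of a separable map $f$ is $\chi(f):=\int\log f^\#\,d\mu_f$. Let $\widetilde f$ be a homogeneous lift with escape rate $\widetilde G$, and factor its Wronskian as $\prod_{j=1}^{2d-2}(\widetilde\omega_j\wedge\cdot)$. Then DeMarco's formula \cite{DeM03} reads
\begin{equation}\label{eq3b}
\chi(f)=\sum_j\widetilde G(\widetilde\omega_j)-\frac2d\log|\Res\widetilde f|.
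\end{equation}
It holds in every characteristic. Indeed, up to a coboundary, $\log f^\#$ equals the right-hand side minus the sum of the normalized Arakelov--Green functions of $\mu_f$ with poles at the critical points $\omega_j$. These functions have mean zero \cite[Chapter 10]{BR10}. In particular, $\chi$ is continuous in families.

Part (a) of the next lemma is known; see \cite{Oku12,FRL25}.

\begin{lemma}\label{lem31}
Assume that $\chi_0:=\chi(f_0)/2>0$.
\begin{enumerate}[label=(\alph*)]
\item The measure $\mu_0$ is carried by classical points, and $f_0$ has a classical repelling cycle.
\item For $t$ near $0$ and $j\ge1$, the function $\varphi_{t,j}:=\min\bigl(1,(1+j\chi_0-\log(f_t^j)^\#)^+\bigr)$ has norm at most $Cj^{-1/2}$ in $L^2(\mu_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\diam f_0(x)\ge f_0^\#(x)\diam x$, Birkhoff's theorem gives $\diam x=0$ almost everywhere. In the natural extension, almost every backward orbit $(x_{-i})$ satisfies $\log(f_0^i)^\#(x_{-i})=2i\chi_0+o(i)$, and hence $\log f_0^\#(x_{-i})=o(i)$. By (P1), the corresponding inverse branches are defined on one disk about $x_0$ and contract it exponentially. By Poincar\'e recurrence, one of them maps the disk strictly into itself.

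(b) Let $u=\log f_t^\#$. Then $\|\Delta u\|\le C$ and $\|\Delta(d^{-i}(f_t^i)_*u)\|\le Cd^{-i}$. By (P3), the covariance of $u$ and $u\circ f_t^i$ is $O(d^{-i})$. Thus $\log(f_t^j)^\#$ has variance at most $Cj$. Its mean is at least $3j\chi_0/2$ for $t$ near $0$, and Chebyshev's inequality applies.
\end{proof}

\subsection{Parameter disks of bounded degree}\label{Sub32}

We call $0$ a \emph{Misiurewicz parameter} if $a$ is not preperiodic and the orbit of $a(0)$ contains a repelling periodic point $x_*$. Let $\pi$ and $\lambda$ be its period and multiplier, and let $x_*(t)$ be its continuation. If $a_m(0)=x_*$, then $a_m(t)-x_*(t)$ is $t^{N_0}$ times a unit near $0$, for some $N_0\ge1$. Each further application of $f^\pi$ multiplies the absolute value of this unit by $|\lambda|$, as long as the point stays near $x_*$.

Thus, for all large $m$ in an arithmetic progression, there is a disk $V=\{|t|\le\rho\}$ with the following properties. The map $a_m$ sends $V$ with degree $N_0$ onto a fixed small disk $B(x_*,r_0)$, it sends $\{|t|\le e^3\rho\}$ onto a fixed disk of radius less than $1$, and
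\begin{equation}\label{eq3c}
\rho\asymp|\lambda|^{-m/(\pi N_0)},\qquad\mu_a(V)\asymp\mu_a(\{|t|\le e^2\rho\})\asymp d^{-m}.
\end{equation}
The mass estimates follow from \eqref{eq3a} and (P2), since $G_0$ is subharmonic and nonconstant on every small disk about $x_*$. We call these disks $V$ \emph{initial disks}.

\begin{proposition}\label{prop32}
Assume that $0$ is a Misiurewicz parameter and that $\chi(f_0)>0$. Then there are $c>0$, $0<\delta<1$, and finitely many disjoint disks $U_l$ of radius $\delta/e$ and positive $\mu_0$-measure with the following property. For every sufficiently small initial disk $V$ and every large $n$, there are at least $cd^n\mu_a(V)$ disjoint disks $W\subset V$ such that:
\begin{enumerate}[label=(\roman*)]
\item $a_n(W)$ is one of the $U_l$;
\item $W$ lies in a disk $W^+\subset V$ which $a_n$ maps onto a disk of radius $\delta$ with degree at most $N_0$.
\end{enumerate}
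\end{proposition}

\begin{proof}
Given $V$, replace $a$ with $a_m$, so that the masses in \eqref{eq3c} become comparable to $1$. All constants below are independent of $V$ and $n$.

\emph{Step 1: from phase space to parameter space.} Let $0<r\le\rho$, and let $T\subset V$ be a set of at most $Cd^i$ classical points. Cover $T$ by disjoint disks of radius $e^2r$ centered in $T$, which we call cells. For each center $s$, let $\varphi_s:\PP^1\to[0,1]$ be piecewise affine with
\begin{equation*}
\|\varphi_s\|_{L^2(\mu_s)}\le\eta\quad\text{and}\quad1+\int(1-\log\diam y)\,d|\Delta\varphi_s|(y)\le B.
\end{equation*}
We claim that, with $s$ denoting the center of the cell containing $t$,
\begin{equation}\label{eq3d}
\mu_a\{t:\dist(t,T)\le r,\ \varphi_s(a_i(t))=1\}\le C(\eta+r^\sigma B).
\end{equation}

Fix a cell $Q$ and put $M=d^i\mu_a(Q)+|T\cap Q|$. For $\nu=1,2$, let
\begin{equation*}
\psi_\nu(t)=\min\bigl(1,\log^+(e^\nu r/\dist(t,T\cap Q))\bigr).
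\end{equation*}
Then $\|\Delta\psi_\nu\|\le2M$, and $\psi_2=1$ on the support of $\psi_1$. The function $u=(a_i)_*\psi_2$ satisfies $\|\Delta u\|\le2M$, and \eqref{eq3a} gives $\int u\,d\mu_s\le CM$. By (P3),
\begin{equation*}
\|u\|_{L^2(\mu_s)}\le CM\quad\text{and}\quad\int u\,d|\Delta\varphi_s|\le CMB.
\end{equation*}
Hence $\Phi=\min(\psi_1,\varphi_s\circ a_i)$ satisfies $\|\Delta\Phi\|\le2\|\Delta\psi_1\|+2\int u\,d|\Delta\varphi_s|\le CMB$. By \eqref{eq3a} and (P2),
\begin{equation*}
d^i\int\Phi\,d\mu_a\le\int\varphi_su\,d\mu_s+Cr^\sigma\|\Delta\Phi\|\le CM(\eta+r^\sigma B).
\end{equation*}
The numbers $M$ have sum at most $Cd^i$, which proves \eqref{eq3d}.

\emph{Step 2: expanding orbits.} We will choose $\varepsilon>0$ small, then $j_0$ large, and then $V$ small. The constants $C$ and $c$ in this step do not depend on these choices. For large $n$, divide $[0,n)$ into consecutive blocks $[i,i+j)$ with
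\begin{equation*}
\frac14\le\frac{j}{j_0+\varepsilon\min(i,n-i-j)}\le1.
\end{equation*}
Their lengths grow geometrically from both ends, so $\sum j^{-1/2}\le C\varepsilon^{-1}j_0^{-1/2}$. Say that $t\in V$ \emph{passes} the block $[i,i+j)$ if $\log(f_t^j)^\#(a_i(t))>j\chi_0$. This is an open condition.

Suppose that a classical parameter $t$ passes all blocks meeting $[0,i)$. Put $x_l=a_l(t)$ and $\Lambda_l=(f_t^l)^\#(x_0)$. Starting from $r_0$, define $r_{l+1}=f_t^\#(x_l)\min(r_l,\kappa f_t^\#(x_l))$. Thus
\begin{equation*}
r_i=\min\Bigl(r_0\Lambda_i,\ \min_{l<i}\kappa f_t^\#(x_l)\Lambda_i/\Lambda_l\Bigr).
\end{equation*}
Since $f^\#\le C$, the product of the $f_t^\#(x_l)$ over any part of a passed block of length $j$ is at least $C^{-j}$. For small $\varepsilon$, it follows that
\begin{equation}\label{eq3e}
\Lambda_i\ge C^{-j_0-\varepsilon i}e^{i\chi_0},\qquad r_i\ge C^{-j_0-\varepsilon i},\qquad r_n\ge\delta:=C^{-j_0}\ \text{ if }i=n.
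\end{equation}
The last bound uses that the block containing $l$ has length at most $j_0+\varepsilon(n-l)$.

We claim that there is a disk $W_i\subset V$ containing $t$ which $a_i$ maps onto $B(x_i,r_i)$ with degree at most $N_0$, and whose radius satisfies
\begin{equation}\label{eq3f}
|W_i|\le\rho\Bigl(\frac{r_i}{r_0\Lambda_i}\Bigr)^{1/N_0}\le\rho\,C^{j_0}e^{-ci}r_i.
\end{equation}
The second inequality follows from \eqref{eq3e} for small $\varepsilon$. Take $W_0=V$. Given $W_l$, let $W_{l+1}\subset W_l$ be the component containing $t$ of $a_l^{-1}(B(x_l,r_{l+1}/f_t^\#(x_l)))$. The degree bound on $W_l$ gives the first inequality in \eqref{eq3f} for $l+1$. By (P1), the map $t'\mapsto f_t(a_l(t'))$ sends $W_{l+1}$ onto $B(x_{l+1},r_{l+1})$ with degree at most $N_0$. It differs from $a_{l+1}$ by at most $C|W_{l+1}|$, which is less than $r_{l+1}$ when $\rho$ is small. Thus $a_{l+1}$ has the same image and degree, and the claim follows.

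Choose two points at distance $1$ from each other and from $a_i(0)$. Let $T_i$ consist of $0$ and their preimages under $a_i$ in $V$. On $\{|t|\le e\rho\}$, the map $a_i$ has a homogeneous lift of norm between $C^{-d^i}$ and $C^{d^i}$, so Jensen's formula gives $|T_i|\le Cd^i$. If a disk of radius $R$ with $|W_i|\le R\le\rho$ about $t$ misses $T_i$, then the Schwarz lemma gives $r_i\le|W_i|/R$. By \eqref{eq3f}, we conclude that
\begin{equation*}
\dist(t,T_i)\le R_i:=\rho\min(1,C^{j_0}e^{-ci}).
\end{equation*}
By density of the classical points, this holds for every $t\in V$ passing the blocks meeting $[0,i)$.

\emph{Step 3: exclusion and counting.} Suppose that $[i,i+j)$ is the first block which $t$ does not pass. For small $\varepsilon$ and $\rho$, we have $C^jR_i<1$. Hence (P1) gives $\varphi_{s,j}(a_i(t))=1$ whenever $|t-s|\le e^2R_i$. The measure $\Delta\varphi_{s,j}$ has total variation at most $Cd^j$, and is supported on points of diameter at least $C^{-j}$. Apply \eqref{eq3d} with $T=T_i$, $r=R_i$ and $B=C^j$. By Lemma \ref{lem31}(b), the parameters failing some block have measure at most
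\begin{equation*}
C\sum\bigl(j^{-1/2}+R_i^\sigma C^j\bigr)\le C\varepsilon^{-1}j_0^{-1/2}+C^{j_0}\rho^\sigma\le\mu_a(V)/4.
\end{equation*}

By Lemma \ref{lem31}(a), finitely many disks of radius $\delta/e^2$ and positive measure carry as much of $\mu_0$ as we wish. Let the $U_l$ be the disks of radius $\delta/e$ containing them. Take a piecewise affine $\varphi:\PP^1\to[0,1]$ which vanishes on the smaller disks and equals $1$ outside the $U_l$. If $V$ is small, then \eqref{eq3d} with $T_n$, $R_n$ and $\varphi$ shows that the parameters passing all blocks with $\varphi(a_n(t))=1$ have measure at most $\mu_a(V)/4$.

The remaining parameters form an open subset of $V$ of measure at least $\mu_a(V)/2$. By Step 2, its classical points lie in components $W$ of the sets $a_n^{-1}(U_l)$ which satisfy (i) and (ii). There are finitely many such components, so they cover the whole subset. Finally, $|W^+|\ge e^{1/N_0}|W|$, and by \eqref{eq3a} the measure $d^n\mu_a$ has a potential bounded by $C$ on $W^+$. Hence $\mu_a(W)\le Cd^{-n}$, which gives the required number of disks.
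\end{proof}

\subsection{Comparison with a second marked point}\label{Sub33}

\begin{proposition}\label{prop33}
In the situation of Proposition \ref{prop32}, let $(g,b)$ be a second pair as in Subsection \ref{Sub31}, with $\mu_b=\kappa_0\mu_a$ for some $\kappa_0>0$. Let $x$ be a marked point such that $x(0)$ lies in the Fatou set of $f_0$ and has infinite backward orbit. Then there are $c>0$ and a nondecreasing map $n\mapsto n'$ with $d_g^{n'}\asymp d^n$ such that the following holds. For every $\varepsilon>0$, there are an initial disk $V$ and a continuous function $\varphi:\PP^1\to[0,1]$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\int\varphi\,d\mu_{g_t}\le\varepsilon$ for $t\in V$;
\item for every large $n$, at least $cd^n\mu_a(V)$ classical parameters $t\in V$ satisfy $a_n(t)=x(t)$ and $\varphi(b_{n'}(t))=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $g_0$ had potential good reduction, then $\mu_b$ would vanish near $0$. Thus $\mu_{g_0}$ has no atoms. We choose a coordinate for $g$ in which it charges two open residue disks. Let $G^f$ and $G^g$ be the potentials in (P2). Fix a small $\theta>0$, and let $n'$ be maximal with $\theta_n:=\kappa_0d_g^{n'}/d^n\le\theta$.

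Let $W\subset W^+$ be as in Proposition \ref{prop32}, and write $\beta=b_{n'}$. Harmonic functions on a disk are constant. Hence, on any open or closed disk in $W^+$ which misses $\beta^{-1}(\zeta_0)$, equation \eqref{eq3a} gives
\begin{equation}\label{eq3g}
G^g_0\circ\beta=\theta_n\,G_0^f\circ a_n+\text{constant}+o(1).
\end{equation}
Here and below, $o(1)$ tends to $0$ as $V$ shrinks, uniformly in $n$ and $W$.

Suppose that $W^+$ meets $\beta^{-1}(\zeta_0)$, and take a point of the intersection with no other below it. The open disks directly below this point are mapped onto open residue disks, and at most one residue disk is omitted. One of the images therefore has positive $\mu_{g_0}$-measure, and we may take it to be one of the two chosen above. The oscillation of $G_0^g$ on it is bounded below, which contradicts \eqref{eq3g} if $\theta$ and $V$ are small. Thus $\beta(W^+)$ lies in a residue disk, and \eqref{eq3g} holds on $W^+$.

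Since $G_0^f$ is nonconstant on each $U_l$, equation \eqref{eq3g} and (P2) show that the disk $\beta(W)$ has radius at least some $c_1>0$. As $|W^+|\ge e^{1/N_0}|W|$, the degree of $\beta$ on $W$ is at most $N_1:=N_0\log(1/c_1)$.

We next show that $\mu_{g_0}$ is carried by classical points. Let $a_n(W)=U_l$ and let $r>0$ be small. By Lemma \ref{lem31}(a), there is a piecewise affine function $0\le\psi\le1$, supported in finitely many disks of radius $r$ in $U_l$, with $\int\psi\,d\mu_{f_0}\ge\mu_{f_0}(U_l)/2$. Integrating \eqref{eq3g} against $\Delta(\psi\circ a_n)$ on $W$ gives, for small $V$,
\begin{equation*}
\int_W(\psi\circ a_n)\,d(\beta^*\mu_{g_0})\ge\theta_n\mu_{f_0}(U_l)/2-o(1)\ge c_2,
\end{equation*}
where $c_2>0$ is independent of $r$. The image under $\beta$ of the support of the integrand is covered by disks of radius $O(r^{1/N_0})$, and it has measure at least $c_2/N_1$. Letting $r\to0$, we see that the classical points have positive measure. By ergodicity, they have full measure.

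Choose $j$ such that every $U_l$ contains a point of $f_0^{-j}(x(0))$. Let $B_l\subset U_l$ be a small disk about that point, contained in the Fatou set. Let $W^-\subset W$ be a component of $a_n^{-1}(B_l)$. For small $V$, the map $a_{n+j}$ is a small perturbation of $f_0^j\circ a_n$ on $W^-$, so some $t\in W^-$ satisfies $a_{n+j}(t)=x(t)$. The ratio $|W^-|/|W|$ is bounded below, so $\beta(W^-)$ has radius at least some $\eta>0$ independent of $V$, $n$ and $W$. Since $G_0^f$ is constant on $B_l$, equation \eqref{eq3g} shows that $G_0^g$ has oscillation $o(1)$ on $\beta(W^-)$.

Given $\varepsilon$, choose finitely many open disks of radius $\eta$, each of positive $\mu_{g_0}$-measure, whose union $O$ has measure greater than $1-\varepsilon/2$. The function $G_0^g$ is nonconstant on each of them. For small $V$, none of them is contained in $\beta(W^-)$, and hence $\beta(t)\notin O$. Choose a piecewise affine $\varphi:\PP^1\to[0,1]$ equal to $1$ outside $O$, with $\int\varphi\,d\mu_{g_0}<\varepsilon$. Then (i) holds for small $V$ by (P2), and (ii) follows after shifting $n$ by $j$.
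\end{proof}

\section{Two marked points on a curve}\label{Sec4}

In this section we prove the following case of Theorem \ref{thm11}.

\begin{theorem}\label{thm41}
Let $(f,a)$ and $(g,b)$ be admissible pairs on a curve $S$, with neither point preperiodic. Assume that there are infinitely many $t\in S(L)$ such that $a(t)$ and $b(t)$ are preperiodic and neither $f_t$ nor $g_t$ is PCF. Then the pairs are related.
\end{theorem}

\subsection{Field reduction and a Misiurewicz parameter}\label{Sub41}

The data and the parameters in the statement are defined over the algebraic closure $L_0$ of a rational function field $k(u_1,\ldots,u_l)$. Let $k_0$ be the algebraic closure of the field generated over $k$ by indeterminates $\xi_i,\eta_i$. Embed $L_0$ in $\overline{k_0(\tau)}$ by $u_i\mapsto\xi_i\tau+\eta_i$. The height over $k_0(\tau)$ restricts to the usual height on $L_0$. Thus an element of $L_0$ has height zero exactly when it lies in $k$. Likewise, for maps and points over $L_0$, canonical height zero is equivalent to preperiodicity.

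We work over a finite extension $K$ of $k_0(\tau)$, enlarged as needed. We freely replace $S$ with smooth affine open subsets and finite covers defined over $L_0$. Let $\mathcal S$ be an affine surface over $k_0$ with generic fiber $S$. We may assume that $f$ and $g$ are separable at every point of $\mathcal S$, and that the lifts in \eqref{eq3b} are regular and nowhere degenerate on $\mathcal S$.

Let $h_a=\deg D_a$ and $h_b=\deg D_b$ be the canonical heights on the curve $S_{\overline K}$. They are positive by \cite{Bak09}, since a constant pair with a preperiodic specialization is preperiodic. Theorem \ref{thm21} gives
\begin{equation}\label{eq4a}
\mu_a/h_a=\mu_b/h_b\ \text{ at every place of }K,\qquad D_a\cdot D_b=0.
\end{equation}
By Lemma \ref{lem23} on $\mathcal S$, the point $b(t)$ is preperiodic whenever $a(t)$ is. Let $D_{\mathrm{crit}}=\sum_jD_{\omega_j}$, where the $\omega_j$ are the critical points of $f$. This class has positive degree on the closure of any parameter in Theorem \ref{thm41}. Hence Lemma \ref{lem23} also gives $D_a\cdot D_{\mathrm{crit}}>0$.

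\begin{lemma}\label{lem42}
There are $t_0\in S(L_0)$ and a place $v$ such that, at $v$, the parameter $t_0$ is Misiurewicz for $(f,a)$ and $\chi(f_{t_0})>0$.
\end{lemma}

\begin{proof}
Let $z_1,\ldots,z_N$ generate $k_0[\mathcal S]$. Let $\mathcal B$ be the compact space of multiplicative seminorms on $k_0[\mathcal S]$ which are trivial on $k_0$ and satisfy $\max_i|z_i|=e$. Let $t\in S(\overline K)$. Each place $w$ of $K(t)$ with $\max_i|z_i(t)|_w>1$ gives a point of $\mathcal B$ after rescaling. Weight this point by the contribution of $w$ to the Weil height of $(z_i(t))_i$. This defines a measure $\nu_t$ on $\mathcal B$.

For $y_1,\ldots,y_m\in k_0[\mathcal S]$, the $\nu_t$-integral of $\log\max(1,|y_1|,\ldots,|y_m|)$ is the Weil height of $(y_i(t))_i$. The rational span of these functions contains $1$, separates points, and is closed under maxima. It is therefore dense in $C(\mathcal B)$. By Theorem \ref{thm21}(b), there is a measure $\nu$ such that $\nu_t\to\nu$ along every sequence of distinct parameters with $a(t)$ preperiodic.

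By \eqref{eq3b}, the Lyapunov exponent of $f$ is a continuous function $\chi$ on $\mathcal B$. The product formula gives $\int\chi\,d\nu_t=h_{D_{\mathrm{crit}}}(t)$, so
\begin{equation*}
\int\chi\,d\nu=D_a\cdot D_{\mathrm{crit}}/h_a>0.
\end{equation*}
Choose $\xi$ in the support of $\nu$ with $\chi(\xi)>0$. By Lemma \ref{lem31}(a), whose proof concerns a single map, $f$ has a repelling periodic point at $\xi$.

Replace $\mathcal S$ with a normal finite cover over which all points of that period are defined, keeping the functions $z_i$. The new limit measure pushes forward to the old one, so we may lift $\xi$ to its support. Some periodic point $x_*$ then has a multiplier $\lambda\in k_0[\mathcal S]$ with $|\lambda(\xi)|>1$. Since $\lambda\ne0$, the backward orbit of $x_*$ is infinite. By Lemma \ref{lem25}, there are infinitely many $t$ for which the orbit of $a(t)$ contains $x_*(t)$. For one of them, $\nu_t$ charges the neighborhood $\{\chi>0,\ |\lambda|>1\}$ of $\xi$.
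\end{proof}

\subsection{The non-polynomial case}\label{Sub42}

\begin{proof}[Proof of Theorem \ref{thm41} when $f$ is not a polynomial]
No fixed point of $f$ is totally ramified. After passing to a cover, we may mark each fixed point together with a different preimage of it. We shrink $S$ so that the two never meet, and take $t_0$ and $v$ from Lemma \ref{lem42}.

At $v$, the map $f_{t_0}$ has a non-repelling fixed point \cite{Ben19}: otherwise the fixed point formula $\sum(1-\lambda)^{-1}=1$ would contradict the ultrametric inequality. Let $x$ be its marked preimage. Then $x$ is not periodic, and $x(t_0)$ is a Fatou point with infinite backward orbit. By \eqref{eq4a}, Proposition \ref{prop33} applies at $t_0$.

On $S\times\PP^1$, the nef class $D_a+D_g$ has geometric degree at least $2h_a>0$. Its height vanishes at $(t,y)$ whenever $a(t)$ is preperiodic under $f_t$ and $y$ is preperiodic under $g_t$. Let $\mathfrak m$ be the limit measure at $v$ in Theorem \ref{thm21}(a). Since $K$ is countable, that theorem has the following consequence. For any test function and any given error, the Galois averages at all points of height zero outside some curve are within that error of the $\mathfrak m$-integral. We may therefore compute $\mathfrak m$ using preperiodic parameters $t$ and high iterated preimages of a non-exceptional preperiodic point of $g_t$. This gives
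\begin{equation*}
\int\psi(t)\varphi(y)\,d\mathfrak m=\frac1{h_a}\int\psi(t)\Bigl(\int\varphi\,d\mu_{g_t}\Bigr)d\mu_a(t)
\end{equation*}
for continuous $\varphi$ and compactly supported continuous $\psi$.

Take $V$ and $\varphi$ from Proposition \ref{prop33}. The compact set $\mathcal K=\{(t,y):t\in V,\ \varphi(y)=1\}$ has measure at most $\varepsilon\mu_a(V)/h_a$. Hence there is a possibly reducible curve $\mathcal Y\subset S\times\PP^1$ such that any point of height zero outside $\mathcal Y$ has at most a proportion $2\varepsilon\mu_a(V)/h_a$ of its conjugates in $\mathcal K$.

The set $\{(t,b_{n'}(t)):a_n(t)=x(t)\}$ is Galois stable and consists of at most $Cd_f^n$ points of height zero. For large $n$, at least $cd_f^n\mu_a(V)$ of them lie in $\mathcal K$. Since $c$ and $C$ do not depend on $\varepsilon$, we may choose $\varepsilon$ so that at least half of this number lie on $\mathcal Y$. The vertical components of $\mathcal Y$ account for a bounded number of them. The other components define a finite set $Y_0$ to which Lemma \ref{lem27} applies.
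\end{proof}

\subsection{The polynomial case}\label{Sub43}

By symmetry, only the case of two polynomials remains. We may assume that they are monic, that their coefficients and $a,b$ are regular on $S$, and that the punctures of $S$ are $K$-rational. At each place, define
\begin{equation*}
\Gamma_a:=\lim_{n\to\infty}d_f^{-n}\log^+|a_n|,\qquad R:=\log\max(1,|\text{coefficients of }f\text{ and }g|).
\end{equation*}
Then $\Delta\Gamma_a=\mu_a$, and $\Gamma_a$ is harmonic where it is positive. At a puncture $P$ with local parameter $z$, we have $\Gamma_a=(\gamma_P(a)+o(1))\log|z|^{-1}$. The numbers $\gamma_P(a)=\lim d_f^{-n}\max(0,-\ord_Pa_n)$ are rational and have sum $h_a$. The same applies to $b$. Choose positive integers $r,s$ with $rh_a=sh_b$. Fix $t_0$ and $v$ as in Lemma \ref{lem42}, a local coordinate $t$ at $t_0$, and a small $v$-adic disk $V$ about $t_0$.

\begin{proof}[Proof of Theorem \ref{thm41} when $f$ and $g$ are polynomials]
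\emph{Step 1: Green functions and degrees.} The functions $\max(r\Gamma_a,s\Gamma_b)$ define a nef adelic divisor, being limits of the corresponding maxima at level $n$. Its degree is $h=\sum_P\max(r\gamma_P(a),s\gamma_P(b))$, and its height vanishes at all preperiodic parameters. By Theorem \ref{thm21}(a), its measure is $(h/h_a)\mu_a$.

On $V$, the harmonic function $r\Gamma_a-s\Gamma_b$ is constant, and it vanishes at $t_0$. Comparing measures on $V$ gives $h=rh_a=sh_b$. Hence $r\gamma_P(a)=s\gamma_P(b)=:\gamma_P$ for every $P$. At every place, $r\Gamma_a-s\Gamma_b$ therefore extends harmonically to the complete curve. It vanishes at $t_0$, so
\begin{equation*}
r\Gamma_a=s\Gamma_b=:\Gamma.
\end{equation*}

Since $\Gamma_b$ does not vanish near $t_0$ at $v$, the cycle of $b(t_0)$ is repelling. Thus \eqref{eq3c} holds for both pairs. The logarithms of the absolute values of the two multipliers are commensurable, so \eqref{eq4a} shows that $\log d_f/\log d_g$ is rational. After iterating, we may assume that $d_f=d_g=d$. Let $q$ be the largest power of $p$ dividing $d$. Admissibility gives $q<d$.

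Let $\gamma(x)$ be the value of $\Gamma$ at the boundary point of $\{|t|_v\le e^x\}$. Its right derivative is $r\mu_a(\{|t|_v\le e^x\})$, and $\gamma(x)\to0$ as $x\to-\infty$. By \eqref{eq3c}, we have
\begin{equation}\label{eq4b}
0<\gamma'(x)\le C\gamma(x)\quad\text{for all sufficiently negative }x.
\end{equation}

\emph{Step 2: a subharmonic limit.} Put $c_0=1/(2\max(r,s))$ and $u_n=b_n^s/a_n^r$. At each place, let $\Omega_n=\{c_0d^n\Gamma>R\}$ and $\Omega=\bigcup_n\Omega_n=\{\Gamma>0\}$. For $|z|>e^R$ we have $|f(z)/z^d-1|\le e^R/|z|$, and similarly for $g$. Hence, on $\Omega_n$,
\begin{equation*}
|a_n|^r=|b_n|^s=\exp(d^n\Gamma),\qquad|u_n|=1,\qquad|u_{n+1}-u_n^d|\le\exp(-c_0d^n\Gamma).
\end{equation*}

Call a puncture $P$ a \emph{pole} if $\gamma_P>0$. For large $n$, the value $u_n(P)\in L_0$ is a unit at every place, so it is a root of unity. Also $u_{n+1}(P)=u_n(P)^d$. After multiplying $r$ and $s$ by a common integer, we may assume that $u_n(P)=1$ for all poles and all large $n$.

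By the maximum principle, every component of $\Omega$ has a pole among its ends. Hence each point of $\Omega$ lies, for large $n$, in a component of $\Omega_n$ ending at a pole. On such a component we have $|u_n-1|<1$, because a function of absolute value $1$ on a connected open set has constant reduction. Therefore $|u_n^d-1|=|u_n-1|^q$ there. Put
\begin{equation*}
\psi_n=q^{-n}\log|u_n-1|,\qquad e_n=c_0d^n/q^{n+1}.
\end{equation*}
The numbers $e_n$ increase to infinity, and on such a component we obtain
\begin{equation}\label{eq4c}
\max(\psi_l,-e_n\Gamma)=\max(\psi_n,-e_n\Gamma)\quad(l\ge n).
\end{equation}
Thus $\psi=\lim\psi_n\le0$ exists on $\Omega$. On each component it is subharmonic or identically $-\infty$. Comparing orders in \eqref{eq4c} shows that $k_P=\lim q^{-n}\ord_P(u_n-1)\in(0,\infty]$ exists for every pole. If $k_P=\infty$, then $\psi/\Gamma\to-\infty$ at $P$. If $k_P<\infty$, there is one $n$ such that $\psi=\psi_n$ near $P$ at every place.

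\emph{Step 3: the limit is $-\infty$ near $t_0$.} At $v$, the set $\Omega\cap V$ is connected, since $\Gamma$ increases towards the boundary of $V$. Link two poles if they are ends of one component of $\Omega$ at some place. For the equivalence relation so generated, let $\mathcal P$ be the class containing the poles of the component which contains $\Omega\cap V$. Put $\kappa=\min_{P\in\mathcal P}k_P/\gamma_P>0$. For every finite $\kappa'$ with $0<\kappa'\le\kappa$, the maximum principle gives
\begin{equation*}
\psi+\kappa'\Gamma\le0
\end{equation*}
on every component with an end in $\mathcal P$, at every place. Indeed, this function is bounded above near the poles. It is also at most $\kappa'\Gamma$, which vanishes on the boundary and has sublogarithmic growth at the other punctures.

Suppose that $\kappa<\infty$, and let $P\in\mathcal P$ attain the minimum. Near $P$, the function $\psi+\kappa\Gamma$ is a fixed multiple of $\log|y|$, where $y$ is a rational function, independent of the place, with $y(P)\ne0,\infty$. By the product formula, its value at $P$ is zero at every place. It therefore vanishes on every component ending at $P$, and all poles linked to $P$ also attain the minimum. Continuing through $\mathcal P$, we obtain $\psi=-\kappa\Gamma$ on $\Omega\cap V$.

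We may assume that $R$ is constant on $V$. For very negative $x$, take the least $n$ with $c_0d^n\gamma(x)>R+1$. The segment from the boundary of $\{|t|_v\le e^x\}$ to that of $V$ lies in a component of $\Omega_n$ ending at a pole. Since $e_n>\kappa$, equation \eqref{eq4c} gives $\psi_n=-\kappa\Gamma$ along it. The slopes of $\psi_n$ lie in $q^{-n}\mathbb Z$, so \eqref{eq4b} gives
\begin{equation*}
q^{-n}\le\kappa\gamma'(x)\le Cd^{-n}.
\end{equation*}
This is impossible as $x\to-\infty$. Hence $\kappa=\infty$, and $\psi=-\infty$ at the boundary point $\zeta$ of $V$. By \eqref{eq4c},
\begin{equation}\label{eq4d}
|u_n-1|\le\exp(-c_0d^n\Gamma/q)\quad\text{at }\zeta\text{, for all large }n.
\end{equation}

\emph{Step 4: the relation.} Fix $j$ with $c_0d^j/q\ge2q^j$, and put $m=(d/q)^j$, which is prime to $p$. The polynomials $f^j(z)^r$ and $g^j(z)^s$ have monic $m$-th roots as Laurent series in $1/z$. These converge for $|z|>e^R$, and their coefficients are polynomials over $\F_p$ in those of $f$ and $g$. Let $\Phi$ and $\Psi$ be their polynomial parts. Let $A_n$ and $B_n$ be the values of the two series at $a_n$ and $b_n$, in the completed residue field of $\zeta$.

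For large $n$, we have $|A_n|=\exp(q^jd^n\Gamma)$, $|B_n/A_n-1|<1$, and $(B_n/A_n)^m=u_{n+j}$. Thus \eqref{eq4d} gives $|A_n-B_n|\le\exp(-q^jd^n\Gamma)$. Also $|A_n-\Phi(a_n)|\le C/|a_n|$, and similarly for $B_n$. Hence $z_n:=\Phi(a_n)-\Psi(b_n)$ satisfies $\log|z_n|\le-cd^n$ at $\zeta$, and therefore on $V$.

If $t$ is a preperiodic parameter, then $\log|z_n(t)|\le CR(t)$ at every place, with $C$ independent of $n$. By Theorem \ref{thm21}, the height defined by $R$ is bounded on these parameters, and all but finitely many of them have a fixed positive proportion of their conjugates in $V$. For large $n$, the product formula therefore gives $z_n(t)=0$ for infinitely many $t$. Thus $\Phi(a_n)=\Psi(b_n)$ for all large $n$, and Lemma \ref{lem26} applies.
\end{proof}

\section{Parameter spaces of any dimension}\label{Sec5}

Let $(f_i,\alpha_i)$, $i\in I$, be admissible pairs on a variety $Z$ over $k$, and put $n=|I|$. After passing to a finite cover and shrinking, we assume that all critical points are marked and that every specialization of every $f_i$ is admissible. For $J\subset I$, call a subvariety $W$ \emph{$J$-good} if, at its generic point, $\alpha_i$ is preperiodic and $f_i$ is not PCF for every $i\in J$. If $J\ne\emptyset$, this forces $\dim W\ge1$.

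\begin{theorem}\label{thm51}
If the $I$-good subvarieties of codimension less than $n$ have Zariski dense union, then some $\alpha_i$ is preperiodic or two of the pairs are related.
\end{theorem}

\subsection{Moving a good subvariety}\label{Sub51}

The case $n=1$ is immediate. Let $n=2$, and suppose that neither point is preperiodic. After shrinking, there is a quasi-finite dominant map $Z\to\mathbb A^N$. Infinitely many good hypersurfaces dominate $\mathbb A^{N-1}$ under the same coordinate projection. Theorem \ref{thm41} then applies to a component of the geometric generic fiber of that projection.

We proceed by induction. Let $n\ge3$, and suppose that the conclusion of Theorem \ref{thm51} fails. By the induction hypothesis, we may shrink $Z$ so that
\begin{equation}\label{eq5a}
\text{for every }J\subsetneq I\text{, every }J\text{-good subvariety has codimension at least }|J|.
\end{equation}
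Call an $I$-good subvariety of codimension $n-1$ \emph{atypical}. The atypical subvarieties have dense union. Write $D_J=\prod_{i\in J}D_{\alpha_i}$. Lemma \ref{lem22} gives $[D_I]_Z=0$.

\begin{lemma}\label{lem52}
If $j\in I$ and $W$ is $(I\setminus\{j\})$-good, then $\alpha_j$ is preperiodic on $W$.
\end{lemma}

\begin{proof}
Consider triples $(Z',J,I')$ as follows. The set $J$ is contained in $I\setminus\{j\}$, the subvariety $Z'\supset W$ is $J$-good of codimension $|J|$, and $I'\subset I\setminus J$ is nonempty with $[D_{I'}]_{Z'}=0$. One such triple is $(Z,\emptyset,I)$. Take one with $|I'|$ minimal.

Suppose that $|I'|\ge2$, and choose $i\in I'\setminus\{j\}$. By minimality, $\alpha_i$ has positive height on $Z'$. Its preperiodicity relation on $W$ cuts out a hypersurface $H$ of $Z'$ containing $W$. By Lemma \ref{lem23}, $(H,J\cup\{i\},I'\setminus\{i\})$ is another triple, a contradiction. Thus $I'=\{l\}$ for some $l$, and $\alpha_l$ is preperiodic on $Z'$. By \eqref{eq5a}, we must have $l=j$.
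\end{proof}

For an atypical $W$, let $\lambda_i(W)$ be the multiplier of the cycle of $\alpha_i|_W$. It is a regular function on $W$. For $i\ne j$, let $Z_{ij}$ be a component containing $W$ of the locus defined by the preperiodicity relations of $\alpha_l|_W$ for $l\ne i,j$. By \eqref{eq5a}, it has codimension $n-2$, and neither $\alpha_i$ nor $\alpha_j$ is preperiodic on it.

\begin{lemma}\label{lem53}
Let $W$ be atypical and let $i\ne j$.
\begin{enumerate}[label=(\alph*)]
\item All but finitely many hypersurfaces of $Z_{ij}$ on which $\alpha_i$ is preperiodic are atypical.
\item If $\lambda_i(W)$ and $\lambda_j(W)$ are nonzero, then they are multiplicatively dependent.
\item Let $\varphi\ne0$ be a regular function on $Z_{ij}$. There are infinitely many atypical $W'\subset Z_{ij}$ such that $\lambda_i(W')$ is not identically zero, but vanishes at a point where $\varphi$ does not.
\end{enumerate}
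\end{lemma}

\begin{proof}
(a) Each $f_l$ has a critical point $\omega_l$ which is not preperiodic on $W$. By Corollary \ref{cor24}, only finitely many hypersurfaces of $Z_{ij}$ make both $\alpha_i$ and $\omega_l$ preperiodic. Now apply Lemma \ref{lem52}.

(b) By (a), Lemma \ref{lem25} and the case $n=2$, the $i$-th and $j$-th pairs are related on $Z_{ij}$. Apply Lemma \ref{lem28}.

(c) Work on $Z_{ij}$, and write $f=f_i$, $a=\alpha_i$ and $\omega=\omega_i$. Let $\Sigma$ be the finite union of the cycles of $f$ which contain a critical point. By Lemma \ref{lem25} for the pair $(f,\omega)$ and the target $\omega$, there are infinitely many hypersurfaces $H$ on which $\omega$ is periodic. Omitting finitely many, we find one on which $a$ is not preperiodic, $\varphi\ne0$, $\omega\notin\Sigma$, and $\omega$ has period $\ell\ge3$. A separable map has at most two exceptional points, so $\omega|_H$ has infinite backward orbit.

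By Lemma \ref{lem25} again, the points $z\in H(k)$ with $a_m(z)=\omega(z)$ for some $m$ are dense in $H$. Discard those with $\varphi(z)=0$ or $\omega(z)\in\Sigma(z)$. Each remaining $z$ lies on a component $W'\ne H$ of $\{a_{m+\ell}=a_m\}$, and infinitely many $W'$ arise in this way. The multiplier of the cycle of $a|_{W'}$ vanishes at $z$. If it vanishes identically on $W'$, then this cycle contains a marked critical point $\omega'$, so $f^\ell(\omega')=\omega'$ on $W'$. By the choice of $z$, this equation does not hold on $Z_{ij}$. Thus this happens for only finitely many $W'$, and (a) completes the proof.
\end{proof}

\subsection{Proofs of the main results}\label{Sub52}

\begin{proof}[Proof of Theorem \ref{thm51}]
Continue the induction, with $1,2,3\in I$. Lemma \ref{lem53}(c) with $(i,j)=(3,1)$ and $\varphi=1$ gives an atypical $W$ with $\lambda_3(W)\notin k$. Form $Z_{12}$ from this $W$, and let $\varphi$ be the multiplier of the cycle of $\alpha_3$ on $Z_{12}$. On every atypical $W'\subset Z_{12}$, it restricts to a positive power of $\lambda_3(W')$.

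Apply Corollary \ref{cor24} to $(f_1,\alpha_1)$ and $(X^2,\varphi)$. Since $\varphi|_W\notin k$, the function $\varphi$ is constant on only finitely many atypical $W'\subset Z_{12}$. Lemma \ref{lem53}(c) with $(i,j)=(1,2)$ therefore gives an atypical $W'$ and a point $z\in W'$ with
\begin{equation*}
\lambda_1(W')\ne0,\quad\lambda_1(W')(z)=0,\qquad\lambda_3(W')\notin k,\quad\lambda_3(W')(z)\ne0.
\end{equation*}
If $\lambda_1(W')^r=\lambda_3(W')^s$, then evaluation at $z$ forces $r=0$, and hence $s=0$. This contradicts Lemma \ref{lem53}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm11}]
Spread out $S$ and the pairs over a finitely generated $k$-subalgebra of $L$. The total space is a variety $Z$ over $k$, of relative dimension $\dim S$ over the spectrum of that algebra. Each parameter in the statement maps to a point of the generic fiber. Its closure in $Z$ is $I$-good, where $I=\{1,\ldots,n\}$, and has codimension at most $\dim S<n$. These closures have dense union, so Theorem \ref{thm51} applies.
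\end{proof}

\begin{proof}[Proof of Corollary \ref{cor12}]
Assume (i). Every $\lambda\notin k$ is transcendental over $k$, so $f_\lambda$ and $g_\lambda$ are not PCF. If infinitely many of the parameters lie outside $k$, then Theorem \ref{thm11} gives (ii). Otherwise $a(\lambda),b(\lambda)\in\PP^1(k)$ for infinitely many $\lambda\in k$, which forces $a,b\in\PP^1(k(\lambda))$.

Assume (ii). If $a,b\in\PP^1(k(\lambda))$, then both points are preperiodic for all but finitely many $\lambda\in k$. For the other cases, note that $f$ is not conjugate to a map over $L$. Indeed, specializing at a general $\lambda\in k$ would show that such a map is PCF. By \cite{Bak09} and Lemma \ref{lem25}, the point $a(\lambda)$ is therefore preperiodic for infinitely many $\lambda$, and the same holds for $b(\lambda)$. This proves (i) if one of $a,b$ is preperiodic. If the pairs are related, then all but finitely many specializations of the invariant curve are finite over both factors. At these parameters, $a(\lambda)$ is preperiodic if and only if $b(\lambda)$ is.
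\end{proof}

\begin{rem}\label{rmk54}
Let $h\in k(X)$ be admissible, with a pole of order at least $2$ at $\infty$ and at least one finite critical value. Under $h(X)+\lambda$, the corresponding critical orbit has poles of growing order at $\lambda=\infty$. Hence Corollary \ref{cor12} applies to this family. This includes the polynomials in \cite[Theorem 1.1]{LN26} for which $h'$ is nonconstant and $\deg h$ is not a power of $p$, now with moving points. We do not recover the remaining polynomials in that theorem, or its explicit description of the relation. Inseparable maps, polynomials of $p$-power degree, and PCF parameters lie outside the scope of Theorem \ref{thm11}.
\end{rem}

\end{document}
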